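\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cyc}{\operatorname{cyc}}

\title{Higher Chow groups are generated by linear cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
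\subjclass[2010]{14C25, 19E15, 19E20, 19D55}

\begin{document}

\begin{abstract}
We prove that, for every field $F$ and all $p$ and $n$, the higher Chow group $CH^p(F,n)\otimes\Q$ is spanned by cycles whose components are projective spaces mapped to the algebraic cube by ratios of linear forms. Up to torsion, this establishes the part of Totaro's hope for a linear description of these groups that concerns generators. The result extends to smooth affine varieties over an infinite field, and it holds integrally when $F$ is algebraically closed. The proof replaces the determinantal Chern cycles on $BGL$ by linear ones. We also prove the stronger, simplicial form of the statement for number fields, and for all infinite fields when $n\le p+2$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Bloch's higher Chow groups $CH^p(X,n)$ describe the rational $K$-theory of a smooth variety $X$ by means of cycles on $X\times\A^n$ \cite{Bl1}. Their definition admits every subvariety in good position, which makes them hard to compute even when $X$ is the spectrum of a field $F$. Nesterenko--Suslin \cite{NS} and Totaro \cite{Tot} identified $CH^p(F,p)$ with Milnor $K$-theory, so this group is generated by rational points. Totaro expressed the hope that all the groups $CH^p(F,n)$ can be computed with ``linear spaces in the right coordinates''; see also \cite{HV}.

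In the cubical model there is a natural meaning for these words. Call a subvariety of the algebraic cube $\square^n$ \emph{linear} if it is the birational image of a projective space under a map
\[
\PP^d\dashrightarrow\square^n,\qquad y\longmapsto\left(\frac{\ell_1(y)}{\ell'_1(y)},\ldots,\frac{\ell_n(y)}{\ell'_n(y)}\right),
\]
where the $\ell_i$ and $\ell_i'$ are linear forms. These are the \emph{fractional linear} cycles of the literature. They include Totaro's curves and the polylogarithm cycles of Bloch and Kriz \cite{BK}, and they are the setting of the explicit calculations in \cite{GM}, \cite{Zh} and \cite{Pet}.

The usual approach to linear representatives goes back to Beilinson, MacPherson and Schechtman \cite{BMS}. A homology class of $GL_p(F)$ determines a cycle made of affine subspaces of codimension $p$ in the algebraic simplex. To obtain all of $CH^p(F,n)_\Q$ in this way, one needs the weight $p$ part of $K_n(F)$ to be detected on $GL_p(F)$. This is a form of Suslin's rank conjecture, which is open. Gerdes \cite{Ger} treated the case $n=p+1$. For number fields the rank conjecture is a theorem of Borel and Yang \cite{BY}, and the generation by linear cycles is stated in \cite{dJ} and \cite{Pet}. However, Li \cite{Li} found a gap in the argument of \cite{dJ} and restated the result as a conjecture. More recently, Bolbachan \cite{Bol} and Kupers, Rudenko and Sierra \cite{KRS} have described $CH^p(F,p+1)_\Q$ and the indecomposable part of $CH^3(F,5)_\Q$ by polylogarithmic symbols. For a general field we know of no result on generation by linear cycles beyond $n=p+1$.

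The goal of this paper is to prove such a result in all bidegrees, without the rank conjecture. We start from the work of Lima-Filho \cite{LF}, who represented the Chern class $\bc_p$ on $B_\bullet GL_N$, for every $N\ge p$, by a determinantal cycle. It is the locus in a simplex where $r=N-p+1$ vectors, each an affine function of the point, become linearly dependent. This locus is linear if $N=p$, but not in general.

Our observation is that it becomes linear once each vector has a simplex of its own. Suppose that the $j$-th vector is $x_j=\sum_i t_{j,i}v_{j,i}$, with independent barycentric coordinates $t_{j,i}$ for each $j$. A relation $\sum_j\mu_jx_j=0$ can then be written as
\[
\sum_{j,i}y_{j,i}\,v_{j,i}=0,\qquad y_{j,i}=\mu_jt_{j,i}.
\]
These are linear equations in $y$, and the $t_{j,i}$ are ratios of linear forms in $y$. (In elimination theory this substitution is called the Cayley trick.) The Alexander--Whitney map provides the independent simplices, and products of simplices are parametrized by cubes. Section \ref{sec:chern} carries this out for a smooth affine variety $X=\Spec R$ over an infinite field. There we call a prime cycle on $X\times\square^n$ linear if it is linear over the generic point of its image in $X$.

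\medskip
\noindent{\bf Theorem \ref{thm:chern}} (abridged){\bf .} {\it For $1\le p\le N$ and every $\xi\in H_n(GL_N(R);\Z)$, the Chern class $\bc_p(\xi)\in CH^p(X,n)$ is represented by an explicit linear cycle.}
\medskip

Since $N$ is unrestricted, Bloch's Riemann--Roch theorem now gives our main result.

\medskip
\noindent{\bf Theorem \ref{thm:main} and Corollary \ref{cor:fields}.} {\it Let $X$ be a smooth affine variety over an infinite field, or the spectrum of an arbitrary field. For all $p$ and $n$, every class in $CH^p(X,n)_\Q$ is represented by a linear cycle with rational coefficients.}

\medskip
\noindent{\bf Theorem \ref{thm:integral}.} {\it If $F$ is an algebraically closed field, then every class in $CH^p(F,n)$ is represented by a linear cycle with integer coefficients.}
\medskip

The closest precursor of our construction, besides \cite{LF}, is Goncharov's formula for Chern classes in terms of configurations of vectors \cite{Gon}. For $N>p$ his cocycle takes values in the bi-Grassmannian complex, whose higher rows are linear spaces of codimension greater than $p$. The coordinates in which we map a linear space to the cube are, within each simplex, those used in \cite{BKLL} to pass from the simplicial to the cubical model.

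In Section \ref{sec:simplex} we return to the simplex. The result there proves Li's conjecture and extends the range of Gerdes by one degree.

\medskip
\noindent{\bf Theorem \ref{thm:simplex}.} {\it Let $F$ be an infinite field and let $p,n\ge1$. Assume that $F$ is a number field or that $n\le p+2$. Then $\bc_p\colon H_n(GL_p(F);\Q)\to CH^p(F,n)_\Q$ is surjective, and every class in $CH^p(F,n)_\Q$ is represented by a combination of affine subspaces of $\Delta^n$.}
\medskip

We should say what is not proved. Our theorems concern generators: we do not show that a linear cycle which bounds must bound a linear chain. We also leave open the simplicial statement for general fields when $n\ge p+3$, and the integral statement for general fields.

\section{Preliminaries on cycle complexes and slant products}\label{sec:prelim}

\subsection{Conventions and notation}
We fix an infinite field $\Bbbk$ and a smooth connected affine $\Bbbk$-variety $X=\Spec R$. Any infinite field $F$ is covered by the choice $\Bbbk=R=F$. We write $A_\Q$ for $A\otimes\Q$.

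Let $f\colon T\to Y$ be a morphism of smooth schemes and let $W$ be a cycle of codimension $p$ on $Y$. If the inverse image of its support has codimension at least $p$, then $f^*W$ denotes the pull-back cycle \cite[\S8.1]{Ful}. This operation is compatible with composition.

Bloch's simplicial complex is $\cZ^p(Y;*)$. The cube $\square^n$ is $\A^n$, with coordinates $u_1,\ldots,u_n$, and its faces are obtained by setting some coordinates equal to $0$ or $1$. The cubical complex $\cZ^p_\square(X;*)$ consists of the cycles of codimension $p$ on $X\times\square^n$ that meet all faces properly, modulo degenerate cycles. Its differential is
\begin{equation}\label{eq:d}
\partial=\sum_{i=1}^n(-1)^{i-1}(\partial_i^1-\partial_i^0),
\end{equation}
where $\partial_i^\varepsilon$ is the restriction to $u_i=\varepsilon$. The substitution $z_i=1-1/u_i$ gives the other common model, $(\PP^1-\{1\})^n$ with faces $z_i=0,\infty$. It does not affect the following definition.

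\begin{definition}\label{def:linear}
A closed subvariety $Z\subset\square^n_K$ over a field $K$ is \emph{linear} if there are linear forms $\ell_i$ and $\ell_i'\neq0$ on a projective space $\PP^d_K$ such that the formulas $u_i=\ell_i/\ell_i'$ define a birational map from $\PP^d_K$ to $Z$.

A closed subvariety $Z\subset X\times\square^n$ is \emph{linear} if its fiber over the generic point $\eta$ of its image in $X$ is linear in $\square^n_{\Bbbk(\eta)}$. A cycle is linear if all its components are.
\end{definition}

\subsection{Two standard facts}\label{subsec:facts}
\begin{enumerate}[(A)]
\item Consider the cycles of codimension $p$ on $X\times\square^m\times\Delta^l$ that meet all products of faces properly, modulo those that are degenerate in a coordinate of the cube. They form a double complex, whose total complex we denote by $\cT^p(X)$. The inclusions
\[
\cZ^p_\square(X;*)\longrightarrow\cT^p(X)\longleftarrow\cZ^p(X;*)
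\]
are quasi-isomorphisms; see \cite[Theorem 4.7]{Lev1} and its proof. We use them to identify the homology of all three complexes with $CH^p(X,*)$.

\item Let $Y$ be smooth and affine, and let $\cF$ be a finite set of morphisms $f\colon T\to Y$ from smooth schemes. Say that a generator $W$ of $\cZ^p(Y;l)$ is in \emph{good position} for $\cF$ if, for every $f\in\cF$ and every face $D\subset\Delta^l$, the inverse image of $W$ in $T\times D$ has codimension at least $p$. These generators span a subcomplex whose inclusion is a quasi-isomorphism \cite[Part I, Ch.~II, Theorem 3.5.14]{Lev2}.
\end{enumerate}

\subsection{Slant products}
Let $G$ be a smooth affine algebraic group over $\Bbbk$, let $E$ be a linear representation of $G$, and put $\Gamma=G(R)$. The bar construction $B_\bullet(G,E)$ has $B_j=G^j\times E$, and its face maps are flat. Following \cite[\S7]{Bl1} and \cite[\S1]{LF}, let $CH^p(B_\bullet(G,E);0)$ be the homology in degree zero of the total complex whose term of degree $k$ is $\prod_j\cZ^p(B_j;j+k)$. For $E=0$ we write $B_\bullet G$.

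A \emph{singular $m$-cube} in $E$ is a morphism $\phi\colon X\times\square^m\to E$. Let $Q_*(E)$ be the complex freely generated by singular cubes, modulo those that do not depend on one of the coordinates, with the differential \eqref{eq:d}. It is a complex of $\Gamma$-modules. Since $Q_*(0)=\Z$, the projection $E\to0$ induces an augmentation $\epsilon\colon Q_*(E)\to\Z$.

The hyperhomology $H_*(\Gamma;Q_*(E))$ is computed by the bar complex. Its generators $(g_1,\ldots,g_j,\phi)$, of degree $j+m$, are morphisms $X\times\square^m\to B_j$.

\begin{lemma}\label{lem:slant}
Pulling back cycles along these morphisms defines a pairing
\[
CH^p(B_\bullet(G,E);0)\otimes H_n(\Gamma;Q_*(E))\longrightarrow CH^p(X,n),\qquad w\otimes\alpha\longmapsto w/\alpha,
\]
which is natural in $(G,E)$.
\end{lemma}

\begin{proof}
Represent $\alpha$ by a finite sum $\sum n_ff$ of generators. Close the set of these $f$ under restriction to faces of the cube and under composition with the face maps of $B_\bullet(G,E)$. The result is a finite set. Let $\cF_j$ be its subset of morphisms with target $B_j$.

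The cycles on $B_j$ in good position for $\cF_j$ form a subcomplex of the double complex $\cZ^p(B_\bullet;*)$. By (B) its inclusion is a quasi-isomorphism for each $j$, and hence on the product total complexes. So $w$ has a representative $(w_j)$ in good position, and any two such representatives differ by the boundary of a chain in good position.

For $f\colon X\times\square^m\to B_j$ in $\cF_j$, the pull-back $f^*w_j$ is an element of $\cT^p(X)$ of degree $m+j$. It is degenerate if $f$ is. Pull-back commutes with the face maps of the cube, of the simplex and of the bar construction. With the usual signs for total complexes, which depend only on $j$ and $m$, the element
\begin{equation}\label{eq:slant}
w/\alpha=\sum_f\pm\, n_f\,f^*w_j
\end{equation}
is therefore a cycle in $\cT^p(X)$, and its class does not depend on the representative $(w_j)$. Enlarging the sets $\cF_j$ shows that it does not depend on the representative of $\alpha$ either, and that the pairing is natural.
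\end{proof}

Taking $G=GL_N$ and $E=0$, the universal Chern class $\bc_p\in CH^p(B_\bullet GL_N;0)$ gives homomorphisms
\[
\bc_p\colon H_n(GL_N(R);\Z)\longrightarrow CH^p(X,n),\qquad \xi\longmapsto\bc_p/\xi,
\]
compatible with stabilization in $N$. Their composites with the Hurewicz map are the Chern classes on $K_n(R)$. For $n\ge1$ these are non-zero rational multiples of the components of the Chern character. Thus Bloch's Riemann--Roch theorem has the following consequence.

\begin{theorem}[{\cite[\S7 and Theorem 9.1]{Bl1}, \cite{Bl2}}]\label{thm:RR}
For $p,n\ge1$ the composite
\[
K_n(R)_\Q\longrightarrow H_n(GL(R);\Q)\xrightarrow{\ \bc_p\ }CH^p(X,n)_\Q
\]
is surjective. It restricts to an isomorphism on the Adams eigenspace of weight $p$.
\end{theorem}

\section{The degeneracy locus and its cocycle}\label{sec:locus}

In this section and the next we fix $1\le p\le N$ and put
\[
G=GL_N,\qquad \Gamma=GL_N(R),\qquad V=\A^N,\qquad r=N-p+1,\qquad E=V^r.
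\]
A point $x=(x_1,\ldots,x_r)$ of $E$ is an $N\times r$ matrix.

\subsection{The locus of dependent columns}
Let $\Sigma\subset E$ be the variety of matrices of rank less than $r$. Let $\Sigma^\circ\subset\Sigma$ be the open subset of matrices that have rank $r-1$ and whose kernel is spanned by a vector with no zero coordinate. Put $\Sigma'=\Sigma-\Sigma^\circ$. All three sets are stable under $G$. Finally, let
\[
\widetilde\Sigma=\Big\{(x,[\mu])\in E\times\PP^{r-1}\ \Big|\ \sum_j\mu_jx_j=0\Big\}.
\]

\begin{lemma}\label{lem:sigma}
The variety $\Sigma$ is irreducible of codimension $p$ in $E$, and $\Sigma'$ has codimension at least $p+1$. The projection $\widetilde\Sigma\to\Sigma$ is an isomorphism over $\Sigma^\circ$.
\end{lemma}

\begin{proof}
The scheme $\widetilde\Sigma$ is a vector bundle of rank $N(r-1)$ over $\PP^{r-1}$. So it is smooth and irreducible, of dimension $Nr-p$, and it maps onto $\Sigma$. Where some minor of size $r-1$ is invertible, Cramer's rule expresses $[\mu]$ as a regular function of $x$ and gives an inverse to the projection. The open set $\Sigma^\circ$ is not empty, so it is dense.
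\end{proof}

The cycle $[\Sigma]$ is $G$-invariant. Placed in $\cZ^p(B_0;0)$, with all other components zero, it is therefore a cocycle on $B_\bullet(G,E)$.

\begin{lemma}\label{lem:porteous}
The class of $[\Sigma]$ in $CH^p(B_\bullet(G,E);0)$ is the pull-back of $\pm\bc_p$ from $B_\bullet G$.
\end{lemma}

\begin{proof}
Let $U$ be the variety of $N\times M$ matrices of rank $N$, with $M$ so large that its complement has codimension greater than $p$. The pull-backs
\[
CH^p(B_\bullet(G,E);0)\longrightarrow CH^p(B_\bullet(G,E\times U);0)\longleftarrow CH^p\big((E\times U)/G\big)
\]
are isomorphisms. For the first we use homotopy invariance and localization. For the second we use Zariski descent, since the quotient map is a Zariski locally trivial torsor.

Under these isomorphisms $\bc_p$ corresponds to the $p$-th Chern class of the bundle associated with $V$, up to a sign that depends on conventions. The class $[\Sigma]$ corresponds to $(\Sigma\times U)/G$. This is the locus where the $r$ tautological sections of that bundle are dependent. By Lemma \ref{lem:sigma} it has the expected codimension, and its determinantal scheme structure is generically reduced. Its class is then the $p$-th Chern class, by the Giambelli--Thom--Porteous formula \cite[Theorem 14.4]{Ful}.
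\end{proof}

\subsection{Transversal cubes}

\begin{definition}\label{def:transversal}
A singular cube $\phi\colon X\times\square^m\to E$ is \emph{transversal} if, for each face $D$ of $\square^m$, including $\square^m$ itself, the set $\phi^{-1}(\Sigma)\cap(X\times D)$ has codimension at least $p$ in $X\times D$.
\end{definition}

Transversal cubes span a $\Gamma$-stable subcomplex $Q^{\pitchfork}_*\subset Q_*(E)$. The assignment $\phi\mapsto\phi^*[\Sigma]$ is a chain map $Q_*^\pitchfork\to\cZ^p_\square(X;*)$. It is $\Gamma$-invariant because $\Sigma$ is stable under $G$. Hence it induces a homomorphism
\[
\cyc\colon H_n(\Gamma;Q^\pitchfork_*)\longrightarrow H_n\big((Q_*^\pitchfork)_\Gamma\big)\longrightarrow CH^p(X,n).
\]

\begin{proposition}\label{prop:compare}
For every $\alpha\in H_n(\Gamma;Q_*^\pitchfork)$ we have $\cyc(\alpha)=\pm\bc_p(\epsilon_*\alpha)$, with a sign that does not depend on $\alpha$.
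\end{proposition}

\begin{proof}
Represent $\alpha$ by a chain built from transversal cubes, and form the sets $\cF_j$ of Lemma \ref{lem:slant}. The members of $\cF_0$ are $\Gamma$-translates of faces of these cubes, so they are transversal. The cocycle $[\Sigma]$ is thus in good position and can be used in \eqref{eq:slant}. Only the terms with $j=0$ contribute, and they give $[\Sigma]/\alpha=\pm\cyc(\alpha)$.

On the other hand, Lemma \ref{lem:porteous} and naturality for the projection $E\to0$ give $[\Sigma]/\alpha=\pm\bc_p/\epsilon_*\alpha$.
\end{proof}

Proposition \ref{prop:compare} leaves us free to choose the transversal cubes. We now choose them so that the resulting cycles are linear.

\section{The linear Chern cycles}\label{sec:chern}

\subsection{One simplex for each column}
Let $\xi\in H_n(\Gamma;\Z)$. Choose a finite simplicial complex $S$ with ordered vertices, a principal $\Gamma$-covering $\widetilde S\to S$, and an $n$-cycle $\sum n_\sigma\sigma$ in $S$ whose image in $H_n(\Gamma;\Z)$ is $\xi$. For example, one may take the second barycentric subdivision of a finite subcomplex of $B\Gamma$ that carries $\xi$.

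The vertices of a simplex of $\widetilde S$ lie over distinct vertices of $S$, and they inherit an order. The simplicial chain complex $C_*(\widetilde S)$ consists of free $\Gamma$-modules.

Choose one lift of each vertex of $S$, and assign to each lift a point of $E(\Bbbk)$. These choices are parametrized by an affine space $\mathbb{W}$ over $\Bbbk$, a product of copies of $E$. Each choice extends uniquely to a $\Gamma$-equivariant map
\[
v=(v_1,\ldots,v_r)\colon\{\text{vertices of }\widetilde S\}\longrightarrow E(R).
\]

We parametrize the $m$-simplex by the $m$-cube through the functions
\begin{equation}\label{eq:t}
t_i=u_1\cdots u_i\,(1-u_{i+1})\quad(0\le i<m),\qquad t_m=u_1\cdots u_m.
\end{equation}
They satisfy
\begin{equation}\label{eq:tails}
t_i+t_{i+1}+\cdots+t_m=u_1\cdots u_i,
\end{equation}
and in particular they add up to $1$. For $w_0,\ldots,w_m\in V(R)$, let $\langle w_0,\ldots,w_m\rangle$ denote the singular $m$-cube $\sum t_iw_i$ in $V$.

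Let $\tau=(a_0,\ldots,a_m)$ be a simplex of $\widetilde S$, and let $\bi$ be a sequence
\[
0=i_0\le i_1\le\cdots\le i_r=m.
\]
Define a singular $m$-cube $\phi_{\tau,\bi}$ in $E$ by letting its $j$-th column be
\begin{equation}\label{eq:phi}
x_j=\big\langle v_j(a_{i_{j-1}}),\,v_j(a_{i_{j-1}+1}),\,\ldots,\,v_j(a_{i_j})\big\rangle,
\end{equation}
in the variables $u_i$ with $i_{j-1}<i\le i_j$. Different columns depend on disjoint sets of variables. We write $x_j=\sum_{i=i_{j-1}}^{i_j}t_{j,i}\,v_j(a_i)$, where the $t_{j,i}$ are the functions \eqref{eq:t} of the $j$-th set of variables.

\begin{lemma}\label{lem:chainmap}
The formula $\Phi(\tau)=\sum_\bi\phi_{\tau,\bi}$ defines a $\Gamma$-equivariant chain map $\Phi\colon C_*(\widetilde S)\to Q_*(E)$ that preserves the augmentations.
\end{lemma}

\begin{proof}
Setting $u_i=1$ in $\langle w_0,\ldots,w_m\rangle$ omits $w_{i-1}$, and setting $u_m=0$ omits $w_m$. Setting $u_i=0$ for $i<m$ gives a cube that does not depend on $u_m$. So \eqref{eq:d} gives
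\[
\partial\langle w_0,\ldots,w_m\rangle=\sum_{i=0}^m(-1)^i\langle w_0,\ldots,\widehat{w_i},\ldots,w_m\rangle
\]
in $Q_*(V)$. Each $v_j$ therefore defines an equivariant chain map $C_*(\widetilde S)\to Q_*(V)$. The map $\Phi$ is the composite
\[
C_*(\widetilde S)\longrightarrow C_*(\widetilde S)^{\otimes r}\longrightarrow Q_*(V)^{\otimes r}\longrightarrow Q_*(V^r).
\]
Here the first arrow is the iterated Alexander--Whitney diagonal, the second is the tensor product of the maps just defined, and the third is the product of cubes. All three are equivariant chain maps that preserve augmentations.
\end{proof}

\begin{lemma}\label{lem:generic}
There is a choice of $v$ such that every $\phi=\phi_{\tau,\bi}$ is transversal and $\phi^{-1}(\Sigma')$ has codimension at least $p+1$.
\end{lemma}

\begin{proof}
Both conditions are invariant under $\Gamma$, so there are only finitely many pairs $(\tau,\bi)$ to consider. Fix one of them, and a face $D$ of the cube. Letting $v$ vary gives a map of trivial vector bundles over $X\times D$,
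\[
\mathbb{W}\times X\times D\longrightarrow E\times X\times D.
\]
This map is surjective. Indeed, the $j$-th column has the form $\sum_it_{j,i}\,\gamma_iw_{j,i}$, with $\gamma_i\in\Gamma$. The vectors $w_{j,i}$ are independent variables on $\mathbb{W}$, since the $a_i$ lie over distinct vertices of $S$. At each point, for each $j$, some $t_{j,i}$ is non-zero, since they add up to $1$.

Hence the inverse image of a closed subset of $E$ of codimension at least $c$ has codimension at least $c$ in $\mathbb{W}\times X\times D$. Its fibers over a dense open subset of $\mathbb{W}$ then have codimension at least $c$ in $X\times D$. Apply this to $\Sigma$ and to $\Sigma'$, using Lemma \ref{lem:sigma}. The intersection of the finitely many open sets so obtained has a $\Bbbk$-point, because $\Bbbk$ is infinite.
\end{proof}

From now on $v$ is as in Lemma \ref{lem:generic}.

\subsection{Linearity}
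Fix an $n$-simplex $\tau=(a_0,\ldots,a_n)$ of $\widetilde S$ and a sequence $\bi$. Consider the projective space $\PP^{n+r-1}$ with the $n+r$ coordinates
\[
y_{j,i},\qquad 1\le j\le r,\quad i_{j-1}\le i\le i_j,
\]
and put $Y_{j,i}=y_{j,i}+y_{j,i+1}+\cdots+y_{j,i_j}$. Let $\Lambda=\Lambda_{\tau,\bi}\subset X\times\PP^{n+r-1}$ be the subscheme defined by the $N$ linear equations
\begin{equation}\label{eq:Lambda}
\sum_{j=1}^r\ \sum_{i=i_{j-1}}^{i_j}y_{j,i}\,v_j(a_i)=0.
\end{equation}

\begin{proposition}\label{prop:linear}
Let $Z$ be a component of the cycle $\phi_{\tau,\bi}^*[\Sigma]$, and let $\eta$ be the generic point of its image in $X$. The formulas
\begin{equation}\label{eq:u}
u_i=\frac{Y_{j,i}}{Y_{j,i-1}}\qquad(i_{j-1}<i\le i_j)
\end{equation}
define a birational map from the projective space $\Lambda_\eta$ to $Z_\eta$. In particular, $\phi_{\tau,\bi}^*[\Sigma]$ is a linear cycle.
\end{proposition}

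\begin{proof}
Write $\phi=\phi_{\tau,\bi}$. Let $O\subset\square^n$ be the complement of the proper faces, and let $P\subset\PP^{r-1}$ be the open set where no coordinate vanishes. The formulas
\[
y_{j,i}=\mu_j\,t_{j,i}(u)
\]
define an isomorphism from $O\times P$ to the open subset of $\PP^{n+r-1}$ where all the $y_{j,i}$ and $Y_{j,i}$ are non-zero. By \eqref{eq:tails}, its inverse is given by \eqref{eq:u} and $\mu_j=Y_{j,i_{j-1}}$. This isomorphism turns the equation $\sum_j\mu_jx_j=0$ into \eqref{eq:Lambda}.

Thus the inverse image of $\widetilde\Sigma$ in $X\times O\times P$ is isomorphic over $X$ to an open subscheme of $\Lambda$. By Lemma \ref{lem:sigma}, the same is true of
\[
Z^\circ=\phi^{-1}(\Sigma^\circ)\cap(X\times O).
\]

Let $\zeta$ be the generic point of $Z$. It has codimension $p$, so by Lemma \ref{lem:generic} it lies neither in $\phi^{-1}(\Sigma')$ nor on a proper face. It is therefore a generic point of $Z^\circ$, and hence of the fiber $Z^\circ_\eta$. That fiber is a non-empty open subscheme of $\Lambda_\eta$, which is a linear subspace of $\PP^{n+r-1}_{\Bbbk(\eta)}$ and so is integral. It follows that $\zeta$ corresponds to the generic point of $\Lambda_\eta$, with the same residue field, and that the coordinates $u_i$ are given there by \eqref{eq:u}.
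\end{proof}

\begin{theorem}\label{thm:chern}
Let $1\le p\le N$ and $\xi\in H_n(GL_N(R);\Z)$. Choose $\sum n_\sigma\sigma$ and $v$ as above, and a lift $\tilde\sigma$ of each $\sigma$ to $\widetilde S$. Then
\[
\mathfrak{L}^p(\xi)=\sum_\sigma n_\sigma\sum_{\bi}\phi_{\tilde\sigma,\bi}^*[\Sigma]\ \in\ \cZ^p_\square(X;n)
\]
is a linear cycle with zero boundary, and it represents $\pm\bc_p(\xi)$ in $CH^p(X,n)$.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:chainmap} and \ref{lem:generic}, $\Phi$ is an equivariant chain map into $Q_*^\pitchfork$. Passing to coinvariants gives a chain map $C_*(S)\to\cZ^p_\square(X;*)$, which sends $\sum n_\sigma\sigma$ to $\mathfrak{L}^p(\xi)$. So this cycle has zero boundary, and it is linear by Proposition \ref{prop:linear}.

Since $C_*(\widetilde S)$ is free over $\Gamma$, we have $H_n(S;\Z)=H_n(\Gamma;C_*(\widetilde S))$. Let $\alpha\in H_n(\Gamma;Q_*^\pitchfork)$ be the image under $\Phi$ of the class of $\sum n_\sigma\sigma$. Then $\mathfrak{L}^p(\xi)$ represents $\cyc(\alpha)$. Because $\Phi$ preserves augmentations, $\epsilon_*\alpha=\xi$. Proposition \ref{prop:compare} completes the proof.
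\end{proof}

\begin{remark}\label{rem:explicit}
Let $X=\Spec F$. Then the scheme $Z^\circ$ is integral or empty. As $\Sigma^\circ$ is smooth, each $\phi_{\tilde\sigma,\bi}^*[\Sigma]$ is either zero or a single subvariety with multiplicity one. In the model $(\PP^1-\{1\})^n$, this subvariety is the closure of the image of the projective space \eqref{eq:Lambda} under
\[
z_i=-\frac{y_{j,i-1}}{y_{j,i}+\cdots+y_{j,i_j}}\qquad(i_{j-1}<i\le i_j).
\]
Each simplex $\sigma$ contributes at most $\binom{n+N-p}{n}$ such linear spaces.
\end{remark}

\begin{example}
Take $X=\Spec F$ and $p=n=1$, so that $r=N$. For an edge $(a_0,a_1)$, put
\[
D_j=\det\big(v_1(a_0),\ldots,v_j(a_0),v_{j+1}(a_1),\ldots,v_N(a_1)\big).
\]
There are $N$ sequences $\bi$, and they give the points $z=D_{j-1}/D_j$ for $1\le j\le N$. Their product is $\det v(a_1)/\det v(a_0)$. Along a loop in $S$ we recover the determinant of the monodromy.
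\end{example}

\section{Generators for higher Chow groups}\label{sec:generators}

\subsection{Rational coefficients}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth affine variety over an infinite field. For all $p,n\ge0$, every class in $CH^p(X,n)_\Q$ is represented by a linear cycle with rational coefficients.
\end{theorem}

\begin{proof}
We may assume that $X=\Spec R$ is connected. If $n=0$, every cycle is linear. If $p=0$ and $n>0$, the group is zero.

Let $p,n\ge1$. By Theorem \ref{thm:RR}, every class is a rational multiple of $\bc_p(\xi)$ for some $N\ge p$ and some $\xi\in H_n(GL_N(R);\Z)$. Now apply Theorem \ref{thm:chern}.
\end{proof}

\begin{corollary}\label{cor:fields}
For every field $F$ and all $p,n\ge0$, every class in $CH^p(F,n)_\Q$ is represented by a linear cycle with rational coefficients.
\end{corollary}

\begin{proof}
If $F$ is infinite, take $\Bbbk=F$. If $F$ is finite, its higher $K$-groups are finite, so $CH^p(F,n)_\Q=0$ for $n>0$.
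\end{proof}

In particular, the groups $CH^p(F,n)_\Q$ are generated by rational varieties. By \eqref{eq:phi}, these can be taken to be defined by equations of degree at most one in each coordinate $u_i$.

\subsection{Integer coefficients}

\begin{theorem}\label{thm:integral}
Let $F$ be an algebraically closed field. For all $p,n\ge0$, every class in $CH^p(F,n)$ is represented by a linear cycle with integer coefficients.
\end{theorem}

\begin{proof}
We may assume that $n\ge p\ge1$. Let $a\in CH^p(F,n)$. By Theorem \ref{thm:RR}, a positive multiple $ka$ equals $\bc_p(x)$ for some $x\in K_n(F)$. The group $K_n(F)$ is divisible \cite{Sus1,Sus2}, so $x=kx'$. The class $\bc_p(x')$ has a linear representative by Theorem \ref{thm:chern}, and $a-\bc_p(x')$ is torsion.

It remains to treat a class $a$ killed by a prime power $m$. Such a class is the Bockstein of an element of $CH^p(F,n+1;\Z/m)$. If $m$ is a power of the characteristic, this group vanishes, because $n+1\ne p$ \cite{GL1}. Otherwise the multiplicative cycle class map identifies it with $H^{2p-n-1}_{\text{\'et}}(F,\mu_m^{\otimes p})$ \cite{GL2}. It is then zero unless $n+1=2p$. In that case it is generated by the $p$-th power of a generator of $CH^1(F,2;\Z/m)\cong\mu_m$.

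Work in the coordinates $z_i$. For $b,c\in F-\{0,1\}$, Totaro's curve
\[
C(b,c)=\Big\{\Big(t,\ \frac{bt-bc}{t-bc}\Big)\Big\}\subset\square^2
\]
is linear, and its boundary is $\pm([b]+[c]-[bc])$, where $[1]=0$. Let $\omega$ be a primitive $m$-th root of unity and put $T=\sum_{i=1}^{m-1}C(\omega,\omega^i)$. Then $\partial T=\pm m[\omega]$, so $T$ generates $CH^1(F,2;\Z/m)$. The Bockstein of its $p$-th power is represented by
\[
\frac1m\,\partial(T^{\times p})=\sum_{i=0}^{p-1}\pm\,T^{\times i}\times[\omega]\times T^{\times(p-1-i)}.
\]
A product of linear subvarieties is linear, since on a product of affine charts its coordinates are ratios of affine functions. So this cycle is linear, and $a$ is a multiple of its class.
\end{proof}

\section{Affine subspaces of the simplex}\label{sec:simplex}

Throughout this section $F$ is an infinite field and $p,n\ge1$.

\begin{proposition}\label{prop:simplex}
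Suppose that $\bc_p\colon H_n(GL_p(F);\Q)\to CH^p(F,n)_\Q$ is surjective. Then every class in $CH^p(F,n)_\Q$ is represented in $\cZ^p(F;n)_\Q$ by a combination of affine subspaces of $\Delta^n$.
\end{proposition}

\begin{proof}
Take $N=p$, so that $r=1$ and $\Sigma=\{0\}\subset V$. We repeat the preceding arguments with singular simplices $\Delta^m\to V$, modulo degenerate ones, in place of singular cubes.

The complex $\cT^p$ is replaced by the total complex of cycles on $\Delta^m\times\Delta^l$ that meet all products of faces properly, modulo degeneracies in $m$. By (B) and homotopy invariance, the inclusion of the edge $m=0$ is a quasi-isomorphism. By symmetry, so is that of the edge $l=0$. The two resulting identifications of the homology with $CH^p(F,n)$ differ by an automorphism $\theta$. The proofs of Lemma \ref{lem:slant} and Proposition \ref{prop:compare} are unchanged, and they give $\cyc=\pm\,\theta\circ\bc_p\circ\epsilon_*$.

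For $\Phi$ take the chain map $(a_0,\ldots,a_m)\mapsto\sum_it_i\,v(a_i)$. It is transversal for a general $v$, by the proof of Lemma \ref{lem:generic}. The inverse image of $0$ under each of these simplices is an affine subspace. So every class $\theta(\bc_p(\xi))$ has a representative of the required form, and these classes span $CH^p(F,n)_\Q$.
\end{proof}

The cycle in this proof is the one of \cite{BMS}. It is also the value of Lima-Filho's Chern cycle for $N=p$ on a general chain, so the main theorem of \cite[\S4]{LF} gives another route to Proposition \ref{prop:simplex}.

Call a class in $H_*(GL_m(F);\Q)$ \emph{toral} if it comes from the diagonal torus. Let $\iota$ be the involution that sends a matrix to its inverse transpose. Part (i) of the next lemma is due to Suslin; see \cite{NS}. The use of $\iota$ in part (ii) follows \cite{KRS}.

\begin{lemma}\label{lem:toral}
Let $m\ge2$ and put $H_{m,d}=H_d(GL_m(F),GL_{m-1}(F);\Q)$.
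\begin{enumerate}[(i)]
\item The space $H_{m,d}$ vanishes for $d<m$, and $H_{m,m}$ is spanned by the images of toral classes.
\item The subspace of $H_{m,m+1}$ on which $\iota$ acts by $(-1)^{m+1}$ is spanned by the images of toral classes.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{app:toral}.
\end{proof}

\begin{theorem}\label{thm:simplex}
Assume that $F$ is a number field or that $n\le p+2$. Then
\[
\bc_p\colon H_n(GL_p(F);\Q)\longrightarrow CH^p(F,n)_\Q
\]
is surjective, and every class in $CH^p(F,n)_\Q$ is represented by a combination of affine subspaces of $\Delta^n$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:simplex}, it suffices to prove surjectivity. If $F$ is a number field, the weight $p$ part of $K_n(F)_\Q$ lies in the image of $H_n(GL_p(F);\Q)$ by \cite{BY}, and Theorem \ref{thm:RR} applies.

Now let $n\le p+2$. We use two consequences of the naturality in Lemma \ref{lem:slant}. First, $\bc_p(\iota x)=(-1)^p\bc_p(x)$. Second, $\bc_p$ vanishes on toral classes of degree $n\ne p$. Indeed, the squaring map of the torus multiplies such a class by $2^n$, and it multiplies the restriction of $\bc_p$ by $2^p$.

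By Theorem \ref{thm:RR}, a given class equals $\bc_p(x)$ for some $m\ge p$ and some $x\in H_n(GL_m(F);\Q)$. We show that $m$ can be lowered as long as $m>p$. If $n\le p$, this follows from the vanishing of $H_{m,n}$.

So let $n>p$. Replacing $x$ by $\frac12(x+(-1)^p\iota x)$, we may assume that $\iota x=(-1)^px$. If $n\le m$, part (i) of Lemma \ref{lem:toral} applies. If $n>m$, then $m=p+1$ and $n=m+1$, so $\iota x=(-1)^{m+1}x$ and part (ii) applies. In both cases there is a toral class $x'$ such that $x-x'$ comes from $GL_{m-1}(F)$. Since $\bc_p(x')=0$, we have lowered $m$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:toral}}\label{app:toral}

Block sum makes $\bigoplus_{m\ge0}C_*(GL_m(F);\Q)$ an $E_\infty$-algebra, graded by the rank $m$, on which $\iota$ acts. Let $\cM$ be an $\iota$-equivariant minimal model. It is a free graded-commutative algebra with decomposable differential. Its space $W_{m,d}$ of generators of rank $m$ and degree $d$ is the rational $E_\infty$-homology in that bidegree. By \cite[Theorems A and B]{GKRW},
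\begin{equation}\label{eq:gkrw}
W_{m,d}=0\qquad\text{for } m\ge2 \text{ and } d\le2m-2.
\end{equation}

In rank one, $W_{1,d}=\Lambda^dF^\times_\Q$, and $\iota$ acts on it by $(-1)^d$. The generators of rank one are cycles, and the subalgebra they generate represents exactly the toral classes. Multiplication by the generator $s\in W_{1,0}$ is the stabilization map. Hence $H_{m,d}$ is the homology of $\cM/s\cM$ in rank $m$ and degree $d$.

Define the \emph{excess} of a homogeneous element to be $d-m$. By \eqref{eq:gkrw}, every generator of $\cM/s\cM$ has non-negative excess. Those of excess $0$ form $W_{1,1}$, and those of excess $1$ form $W_{1,2}\oplus W_{2,3}$. This proves (i). It also shows that the chains of $\cM/s\cM$ of rank $m$ and degree $m+1$ are
\[
\big(W_{1,2}\otimes\Lambda^{m-1}W_{1,1}\big)\ \oplus\ \big(W_{2,3}\otimes\Lambda^{m-2}W_{1,1}\big).
\]
The first summand consists of images of toral cycles, and $\iota$ acts on it by $(-1)^{m+1}$. To prove (ii), it suffices to show that $\iota$ acts trivially on $W_{2,3}$, since it then acts on the second summand by $(-1)^m$. This is a special case of a result of \cite{KRS}; we include a direct argument.

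The multiplication map $F^\times\times SL_2(F)\to GL_2(F)$, where $F^\times$ is the center, has finite kernel and a cokernel of exponent two. Therefore
\[
H_*(GL_2(F);\Q)\cong\Lambda^*F^\times_\Q\otimes H_*(SL_2(F);\Q)_{F^\times}.
\]
The involution inverts the center and is inner on $SL_2(F)$. So its $(-1)$-eigenspace in degree $3$ is
\[
\Lambda^3F^\times_\Q\ \oplus\ \big(F^\times_\Q\otimes H_2(SL_2(F);\Q)_{F^\times}\big).
\]
Since $W_{2,2}=0$, every class in $H_2(GL_2(F);\Q)$ is toral. Multiplication by the center preserves the torus, so the whole eigenspace consists of toral classes.

Now let $w\in W_{2,3}$ satisfy $\iota w=-w$. Its differential lies in $s\,W_{1,2}\oplus\Lambda^2W_{1,1}$, where $\iota$ acts trivially, so $w$ is a cycle. Its class is toral by the previous paragraph. Thus $w$ is the sum of a decomposable element and a boundary. Boundaries are decomposable because $\cM$ is minimal, and so $w=0$. \qed

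\end{document}
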